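\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsthm,amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{question}[theorem]{Question}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\epsilon}
\newcommand{\ac}{\mathrm{ac}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\dens}[1]{\left\langle #1\right\rangle}

\title{Extended states on trees at strong disorder without independence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For the Anderson model on the $D$-regular tree, absolutely continuous spectrum survives up to disorder of order $D\log D$. The proof relies on the independence of the potential. We show that, apart from logarithmic factors, invariance is enough: every automorphism-invariant potential with $1+\E|V(o)|\le D/(\log D)^C$ has absolutely continuous spectrum with positive probability. The same holds for every invariant percolation with edge marginal at least $(\log D)^C/D$. Both ranges are optimal up to a power of $\log D$, and both follow from one theorem on unimodular random trees.
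\end{abstract}

\section{Introduction}

Our subject is the extended states problem on trees for general homogeneous disorder. We answer the following form of it for all large degrees, locating both thresholds up to logarithmic factors. Definitions and earlier results come after the question; see \cite{AWbook,Btour} for more background.

\begin{question}[Extended states without independence]\label{q.main}
Let $\TT_D$ be the $D$-regular tree.
\begin{enumerate}
\item[{\bf (A)}] Let $V$ be a random potential on $\TT_D$ with an automorphism-invariant law. Up to what size of $V$ must the Schr\"odinger operator have absolutely continuous spectrum, whatever the correlations are?
\item[{\bf (B)}] Let $\omega$ be an invariant bond percolation on $\TT_D$ with edge marginal $p$. For which $p$ must the adjacency operator of $\omega$ have absolutely continuous spectrum?
\end{enumerate}
\end{question}

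Given a graph of bounded degree and a real function $V$ on its vertices, the {\it Schr\"odinger operator} is the self-adjoint operator
$$
(H\psi)(x):=\sum_{y\sim x}\psi(y)+V(x)\psi(x)
$$
on $\ell^2$. For $V=0$ it is the {\it adjacency operator}. We write $\mu_x$ for the spectral measure of $H$ at the vector $\delta_x$, and $\mu_x^\ac$ for its absolutely continuous part. When $H$ is random, these refer to a single realization.

For small i.i.d.\ potentials on $\TT_D$, absolutely continuous spectrum was found by Klein \cite{Klein}; see also \cite{FHS}. Aizenman, Sims and Warzel \cite{ASW} relaxed independence to {\it weak correlation}: the joint law of the potential on two sibling subtrees has to dominate a constant multiple of the product of its marginals. Certain specific strongly correlated potentials are treated in \cite{FHScor}. All these results concern weak disorder. Some hypothesis on the law is necessary, since an arbitrarily weak radial i.i.d.\ potential destroys the absolutely continuous spectrum of the rooted tree \cite{ASW}.

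At strong disorder, delocalization is caused by resonances between distant vertices. Aizenman and Warzel \cite{AW} made this mechanism rigorous for i.i.d.\ potentials with a regular density. Using their criterion, Bapst \cite{Bapst} showed that the critical disorder is of order $D\log D$. For the uniform distribution on $[-\lambda,\lambda]$ with $\lambda\ge CD\log D$, the spectrum is pure point \cite{AM}.

The situation for Question~\ref{q.main}~(B) is similar. Absolutely continuous spectrum is known for several classes of Galton--Watson trees \cite{Keller,Bperc,AB}, including Bernoulli percolation of large mean degree, while it is absent just above the percolation threshold \cite{BO}. For general unimodular trees, Bordenave, Sen and Vir\'ag \cite{BSV} and Salez \cite{Salez} control the atoms of the averaged measure $\E\mu_o$. This does not determine the type of $\mu_o$ itself: the average can have an absolutely continuous part even though $\mu_o$ is almost surely singular \cite{BCS,BO}.

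Our result assumes nothing about the law beyond unimodularity, a degree bound, and one inequality between two expectations.

\begin{theorem}\label{main}
There is an absolute constant $C_0$ with the following property. Let $(T,o;V)$ be a unimodular random tree with a real potential, with degrees at most $D$, where $D\ge3$. If
\begin{equation}\label{hyp}
\big(\E\deg(o)\big)^2\ \ge\ (\log D)^{C_0}\;\E\big[\deg(o)\,(1+|V(o)|)\big]\ >\ 0,
\end{equation}
then $\E\,\mu_o^\ac(\R)\ge D^{-2}$.
\end{theorem}

An invariant potential on $\TT_D$ is unimodular, and so is the cluster of the root in an invariant percolation \cite{AL}. Hence we get the following.

\begin{corollary}\label{answer}
In Question~\ref{q.main}, there is absolutely continuous spectrum with positive probability whenever
$$
{\bf (A)}\quad 1+\E|V(o)|\le \frac{D}{(\log D)^{C_0}},\qquad\qquad {\bf (B)}\quad p\ge\frac{(\log D)^{C_0}}{D}.
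$$
If the process is ergodic, this holds almost surely.
\end{corollary}

The conclusion fails for some i.i.d.\ potentials of size $CD\log D$, and for Bernoulli percolation with $p\le 1/(D-1)$. So the two thresholds are $D^{1+o(1)}$ and $D^{-1+o(1)}$, as in the independent case. The theorem also has a deterministic consequence for finite graphs.

\begin{corollary}\label{finite}
Let $\Gamma_n$ be finite graphs with degrees at most $D$, where $D\ge 3$, with girth tending to infinity, and with average degree at least $(1+\lambda)(\log D)^{C_0}$. Put any potential bounded in modulus by $\lambda$ on $\Gamma_n$, and let $(\psi_i)$ be any orthonormal eigenbasis of the Schr\"odinger operator. Then, for every $\eps>0$,
$$
\liminf_{n\to\infty}\ \frac1{|\Gamma_n|}\sum_i\sum_{x}|\psi_i(x)|^2\,\one\{|\psi_i(x)|\le\eps\}\ \ge\ D^{-2}.
$$
\end{corollary}

Condition \eqref{hyp} can hold only for large $D$. Our proof does not decide whether $(\log D)^{C_0}$ can be replaced by a constant, nor whether the spectrum is purely absolutely continuous in some interval.
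\medskip

Here is the plan of the proof. If the spectrum is singular, each Green function $G_{xy}$ is real on the real axis, which forces it to have a Cauchy tail: it is $U$ times its typical size on a proportion about $1/U$ of the energies. Thus the {\it mass} of a family of paths, meaning their density times the size of their Green functions, is preserved when we pass to rarer and stronger resonances. We do this until the paths that remain barely meet, and then join them in pairs at their common endpoints. Up to logarithms, this turns mass $m$ into mass $m^{3/2}$. The edges of $T$ start with a large mass by \eqref{hyp}, so repeating the step violates a trivial upper bound.

The idea that many resonances force delocalization is due to \cite{AW}. There, one generation of resonances suffices because of independence, and the iteration is our replacement for that. Mass transport was applied to the resolvent recursion in \cite{Salez}. The use of planar Brownian motion for tail estimates on analytic functions is classical; see \cite{Davis,Durrett}.
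\medskip

Finally, recall from \cite{AL} that a random rooted marked graph $(T,o;V)$ is {\it unimodular} if it satisfies the {\it mass transport principle}
$$
\E\sum_x\phi(T,V,o,x)=\E\sum_x\phi(T,V,x,o)
$$
for every nonnegative measurable $\phi$ that is invariant under isomorphisms.

\section{Construction of the weighted Green functions and the random energy}

Put $k:=\E\deg(o)$ and $L:=\log D$. We assume \eqref{hyp} and, for a contradiction, that
\begin{equation}\label{contra}
\E\,\mu_o^\ac(\R)<D^{-2}.
\end{equation}
Since \eqref{hyp} gives $D\ge k\ge L^{C_0}$, a large $C_0$ allows us to assume that $D$ and $k$ exceed any given absolute constant. The letters $c,C$ denote positive absolute constants, independent of $C_0$. We write $X\lesssim Y$ for $X\le L^CY$. A hypothesis $X\gg Y$ means that $X\ge L^CY$ for a sufficiently large absolute constant $C$.

For $\Im z>0$, let $G_{xy}(z)=G_{yx}(z)$ be the matrix entries of $(H-z)^{-1}$. For an oriented edge $e=(x,y)$, let $\zeta_e(z)$ be the diagonal Green function at $y$ of the restriction of $H$ to the component of $y$ in $T\setminus\{x\}$. The functions $G_{xx}$ and $\zeta_e$ are {\it Herglotz}, that is, holomorphic maps of the upper half-plane into itself, and their modulus is at most $1/\Im z$. We use the standard identities (see \cite{Klein,AWbook})
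\begin{equation}\label{rec}
-\frac1{G_{xx}}=z-V(x)+\sum_{y\sim x}\zeta_{(x,y)},\qquad
-\frac1{\zeta_{(x,y)}}=z-V(y)+\sum_{y'\sim y,\ y'\ne x}\zeta_{(y,y')},
\end{equation}
and, along a path $x_0,\dots,x_r$,
\begin{equation}\label{prod}
G_{x_0x_r}=G_{x_0x_0}\prod_{i=1}^r\big(-\zeta_{(x_{i-1},x_i)}\big)=\frac{G_{x_0x_j}\,G_{x_jx_r}}{G_{x_jx_j}}\qquad(0\le j\le r).
\end{equation}

We first choose a starting point for $z$, together with weights that balance vertices of different degrees. The {\it density} of a set of edges is half the expected number of its members at $o$, so that all the edges together have density $k/2$. Let
$$
\lambda:=\frac4k\,\E\big[\deg(o)(1+|V(o)|)\big]\le\frac{4k}{L^{C_0}}.
$$
By mass transport and Markov's inequality, the edges with $|V|>\lambda$ at some endpoint have density at most $k/4$. Those with both endpoint degrees below $k/4$ have density at most $k/8$. Splitting the other edges dyadically by their larger endpoint degree, we find a number $a\in[k/4,D]$ with the following property. Let
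$$
W:=\{x:\ \deg(x)<2a,\ |V(x)|\le\lambda\},
$$
and call an edge {\it initial} if both its endpoints are in $W$ and one of them has degree at least $a$. Then the initial edges have density at least $ck/L$. Define
$$
\eta:=100\max\{\lambda,\sqrt a\},\qquad z_0:=(1+i)\eta,\qquad f(x)^2:=\eta\Big(1+\frac{\deg(x)}k\Big),
$$
and the {\it weighted Green functions} $g_{xy}:=f(x)f(y)G_{xy}$. Clearly
\begin{equation}\label{norm}
\E|g_{oo}(z_0)|\le2.
\end{equation}

If $x\in W$, then by \eqref{rec}, both $-1/G_{xx}(z_0)$ and $-1/\zeta_{(y,x)}(z_0)$ are within $\lambda+2a/\eta\le|z_0|/100$ of $z_0$. For an initial edge $xy$, it follows that $G_{xy}(z_0)$ equals $-z_0^{-2}=i/(2\eta^2)$ up to a relative error below $1/40$. Therefore, at $z_0$,
\begin{equation}\label{init}
3D\ \ge\ \Im g_{xy}\ \ge\ \frac{|g_{xy}|}2\ \ge\ \frac{\sqrt{a/k}}{5\eta}\ \ge\ c\min\Big\{\frac1\lambda,\frac1{\sqrt k}\Big\},
\qquad |g_{xy}|\le\min\{|g_{xx}|,|g_{yy}|\}.
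\end{equation}
The last inequality holds because $|g_{xy}/g_{xx}|\le\sqrt{1+2a/k}\,/\eta\le1$, and symmetrically. If $x,y\in W$ are at distance at least $2$, then \eqref{prod} gives
\begin{equation}\label{far}
|g_{xy}(z_0)|\le\frac{1+2a/k}{\eta^2}<\frac1k.
\end{equation}

Now let $z_t$ be a planar Brownian motion started at $z_0$, independent of $(T,o;V)$, and let $\rho$ be its hitting time of $\R$. We write $h(t)$ for $h(z_t)$. Stopping times refer to the Brownian filtration $(\cF_t)$, with the marked tree held fixed. They take values in $[0,\rho]\cup\{\infty\}$, and statements about them are made on the event that they are finite.

A Herglotz function $h$ almost surely has a finite limit as $t\uparrow\rho$, equal to its nontangential boundary value at $z_\rho$; see \cite{Durrett}. The limit is nonzero, since $-1/h$ is also Herglotz. So all the $g_{xy}(t)$ are continuous and nonzero on $[0,\rho]$. The boundary value of $\Im G_{oo}$ is $\pi$ times the density of $\mu_o^\ac$, and the density of $z_\rho$ is at most $1/(\pi\eta)$. Hence \eqref{contra} implies
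\begin{equation}\label{leak}
\E\,\Im g_{oo}(\rho)\le(1+D/k)\,D^{-2}\le 1/D.
\end{equation}
This is the only use of \eqref{contra}.

For any holomorphic $h$, the process $h(t)$ is a time-changed planar Brownian motion, possibly stopped. So, for any stopping time $\sigma$ and $s>0$,
\begin{equation}\label{ruin}
\P\big(\text{after time $\sigma$, $h$ gets to distance $s$ from $h(\sigma)$ before $\Im h$ vanishes}\ \big|\ \cF_\sigma\big)\le \frac{C|\Im h(\sigma)|}{s}.
\end{equation}
Say that a vertex $x$ is {\it $\theta$-lit at time $t$} if $|g_{xx}(t')|\ge\theta$ for some $t'\le t$, and simply {\it $\theta$-lit} if this holds at time $\rho$. By \eqref{norm} and \eqref{ruin},
\begin{equation}\label{boole}
\P(o\text{ is $\theta$-lit})\le C/\theta.
\end{equation}

For an oriented edge $e$ starting at $x$, put $J_e:=\Im\zeta_e/f(x)^2$ and $R_e:=|g_{xx}|^2J_e$. Taking imaginary parts in \eqref{rec},
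\begin{equation}\label{current}
\sum_{e\text{ from }x}R_e\le\Im g_{xx}.
\end{equation}
The next lemma is a maximal version of this inequality.

\begin{lemma}\label{maxR}
For every $\theta>0$, we have $\ \E\,\#\{e\text{ from }o:\ R_e(t)\ge\theta\text{ for some }t\le\rho\}\le CL/\theta$.
\end{lemma}

\begin{proof}
For $j\ge0$, let $U_j:=2^j\theta$, and let $\tau_j$ be the first time when $o$ is $U_j$-lit. If $R_e(t)\ge\theta$, then by \eqref{current} we have $U_j\le|g_{oo}(t)|<2U_j$ for some $j\ge0$. For this $j$, we get $t\ge\tau_j$ and $J_e(t)\ge\theta/(4U_j^2)$.

Each $J_e(t)$ is a nonnegative local martingale, and $\sum_eJ_e(\tau_j)\le1/U_j$ by \eqref{current}. By the maximal inequality, given $\cF_{\tau_j}$, the expected number of edges $e$ from $o$ for which $J_e$ is at least $\theta/(4U_j^2)$ at some time $t\ge\tau_j$ is at most $\min\{2^{j+2},D\}$. Using \eqref{boole}, the total is at most $\sum_{j\ge0}\min\{2^{j+2},D\}\,C/(2^j\theta)\le CL/\theta$.
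\end{proof}

A {\it link} of length $r\ge1$ is an unoriented path with $r$ edges whose endpoints $x,y$ lie in $W$. Its two {\it ends} are its first edge $e$ oriented away from $x$, and its first edge $e'$ oriented away from $y$. To a link we associate the functions
$$
F:=g_{xy},\qquad \gamma:=\min\{|g_{xx}|,|g_{yy}|\},\qquad S:=\frac{|F|^2}{|g_{xx}g_{yy}|},\qquad b:=\frac{F}{g_{xx}g_{yy}-F^2}.
$$
The denominator of $b$ does not vanish in the upper half-plane, because it is the determinant of a matrix with positive definite imaginary part.

\begin{lemma}\label{stay}
Consider a link of length $r\le L^2$ and a stopping time $\sigma$. Given $\cF_\sigma$, with probability $\gtrsim1$ we have
$$
|F(\rho)|\ge|F(\sigma)|/3,\qquad |g_{xx}(\rho)|\lesssim|g_{xx}(\sigma)|,\qquad |g_{yy}(\rho)|\lesssim|g_{yy}(\sigma)|.
$$
\end{lemma}

\begin{proof}
By \eqref{prod}, $\pm F$ is a product of $r+1$ Herglotz functions. So $F$ has a holomorphic logarithm whose imaginary part stays in an interval of length $\pi(r+1)$. The real and imaginary parts of $\log F(t)$ have the same quadratic variation. Hence $\log|F(\rho)/F(\sigma)|$ has conditional mean $0$ and variance at most $\pi^2(r+1)^2$. By the one-sided Chebyshev inequality, it exceeds $-1$ with probability at least $c/r^2$. By \eqref{ruin}, if $C$ is large enough, then the probability that $|g_{xx}|$ or $|g_{yy}|$ grows by a factor of more than $Cr^2$ is at most $c/(2r^2)$.
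\end{proof}

The function $b$ is the effective coupling between the endpoints of the link. It is nearly constant as soon as $R_e$ and $R_{e'}$ are small.

\begin{lemma}\label{frozen}
Let $B\ge1$ and $\iota>0$. Suppose that at a stopping time $\sigma<\rho$ a link satisfies $\gamma\ge|F|/B$, $S\le1/2$ and $R_e,R_{e'}\le\iota|F|$. Then, for all $\delta>0$,
$$
\P\Big(\sup_{\sigma\le t<\rho}|b(t)-b(\sigma)|>\delta|b(\sigma)|\ \Big|\ \cF_\sigma\Big)\le\frac{CB\iota}\delta.
$$
\end{lemma}

\begin{proof}
Let $M$ be the $2\times2$ matrix of weighted Green functions on $\{x,y\}$, with columns $M_x,M_y$ and determinant $\Delta$. Then $b$ is the off-diagonal entry of $-M^{-1}$. For $r=1$, the Schur complement formula shows that $b$ is constant. For $r\ge2$, it gives
$$
-M^{-1}=\begin{pmatrix}d_x&0\\0&d_y\end{pmatrix}+\Sigma,\qquad \Sigma=\begin{pmatrix}\alpha&b\\b&\alpha'\end{pmatrix}.
$$
Here $d_x=-1/g_{xx}-\zeta_e/f(x)^2$ has positive imaginary part by \eqref{rec}, and similarly for $d_y$. The matrix $\Sigma$ consists of the Green functions, at the neighbors of $x$ and $y$, of the component of $T\setminus\{x,y\}$ lying between $x$ and $y$, multiplied on both sides by $\mathrm{diag}(f(x),f(y))^{-1}$. In particular, $\Im\Sigma$ is positive semidefinite.

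At time $\sigma$, consider the seminorm $\|\xi\|^2:=\xi^*(\Im\Sigma)\xi$. The $(x,x)$ entry of the identity $\Im M=M^*\Im(-M^{-1})M$ gives
$$
\|M_x\|^2\le\Im g_{xx}-|g_{xx}|^2\Im d_x=R_e,
$$
and likewise $\|M_y\|^2\le R_{e'}$. The two coordinate vectors are $(g_{yy}M_x-FM_y)/\Delta$ and $(g_{xx}M_y-FM_x)/\Delta$, so
$$
\sqrt{\Im\alpha\,\Im\alpha'}\le\iota|F|\,\frac{(|g_{xx}|+|F|)(|g_{yy}|+|F|)}{|\Delta|^2}.
$$
Since $S\le1/2$, we have $|\Delta|\ge|g_{xx}g_{yy}|/2$, and the larger of $|g_{xx}|,|g_{yy}|$ is at least $|F|$. The smaller is at least $|F|/B$. Therefore $\sqrt{\Im\alpha\,\Im\alpha'}\le8B\iota|b|$.

Let $\beta$ be the value of $\sqrt{\Im\alpha'/\Im\alpha}$ at time $\sigma$, and put $h_\pm:=\beta\alpha+\beta^{-1}\alpha'\pm2b$. Each of these functions is Herglotz or a real constant, and
$$
\Im h_+(\sigma)+\Im h_-(\sigma)=4\sqrt{\Im\alpha(\sigma)\Im\alpha'(\sigma)}\le32B\iota|b(\sigma)|.
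$$
As $b=(h_+-h_-)/4$, the claim follows from \eqref{ruin}.
\end{proof}

\section{Properties of packings of links}

From now on, all weights, stopping times and sets are measurable functions of the unrooted marked tree and the Brownian path, and they commute with isomorphisms. The mass transport principle applies to them after conditioning on the Brownian path.

Fix a length $r$. For nonnegative weights $w=(w_\ell)$ on the links of length $r$, define their {\it density} by
$$
\dens w:=\frac12\,\E\sum_{\ell:\ o\text{ is an endpoint of }\ell}w_\ell.
$$
By mass transport, if each link distributes its weight among its vertices, then the expected amount received by $o$ is $\dens w$. Write $\ell\ni e$ if $e$ is an end of $\ell$. We call $w$ a {\it packing} if
$$
\sum_{\ell\ni e}w_\ell\le1\quad\text{for every oriented edge }e.
$$
The links of a packing may overlap arbitrarily away from their ends. For a packing $w$ and a set $\cE$ of oriented edges, mass transport gives
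\begin{equation}\label{count}
\dens{w_\ell\,\one\{\ell\text{ has an end in }\cE\}}\le\E\,\#\{e\in\cE:\ e\text{ starts at }o\}.
\end{equation}
Also, $\dens w\le k/2$ directly from the definition.

A packing may depend on the whole Brownian path. A standard projection argument removes the dependence on the future, at the cost of a constant factor.

\begin{lemma}\label{adapt}
Let $\sigma_\ell$ be stopping times, and let $w$ be a packing with $w_\ell=0$ on $\{\sigma_\ell=\infty\}$. Then there is a packing $q$ such that $q_\ell$ is $\cF_{\sigma_\ell}$-measurable, $q_\ell=0$ on $\{\sigma_\ell=\infty\}$, and $\dens q\ge\dens w/8$.
\end{lemma}

\begin{proof}
Let $p_\ell:=\E(w_\ell\mid\cF_{\sigma_\ell})$, so that $\dens p=\dens w$. For an end $e$ of $\ell$, put
$$
Q_e(\ell):=\sum_{\ell'\ni e}p_{\ell'}\one\{\sigma_{\ell'}\le\sigma_\ell\}\ \le\ Q_e:=\sum_{\ell'\ni e}p_{\ell'}.
$$
Note that $Q_e(\ell)$ is $\cF_{\sigma_\ell}$-measurable. Set $q_\ell:=p_\ell/4$ if $Q_e(\ell)\le4$ for both ends $e$ of $\ell$, and $q_\ell:=0$ otherwise. To see that $q$ is a packing, fix $e$ and consider a retained link $\ell\ni e$ with the largest $\sigma_\ell$. Furthermore, with the tree held fixed,
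$$
\E\sum_{\ell\ni e}p_\ell Q_e(\ell)=\E\sum_{\ell\ni e}w_\ell Q_e(\ell)\le\E\, Q_e.
$$
By Markov's inequality and mass transport, the discarded part of $p$ has density at most $\frac14\E\sum_{e\text{ from }o}Q_e=\dens p/2$.
\end{proof}

Next, a vertex set cannot carry many links on which $S$ is large.

\begin{lemma}\label{strong}
Let $X$ be a set of vertices, and let $0<\delta\le1$. If a packing $w$ is supported on links that have both endpoints in $X$ and satisfy $S(\rho)>\delta$, then $\dens w\le2\,\P(o\in X)/\delta$.
\end{lemma}

\begin{proof}
Fix $z$ in the upper half-plane. Put $I_x:=\Im(-1/G_{xx})$, and $\pi_e:=\Im\zeta_e/I_x$ for $e$ starting at $x$. By \eqref{rec}, $\sum_{e\text{ from }x}\pi_e<1$. Taking imaginary parts in \eqref{rec} repeatedly along a link, and using \eqref{prod}, we get
$$
\pi_eI_x\ge|G_{xy}/G_{xx}|^2\,(1-\pi_{e'})I_y.
$$
Multiplying this by the same inequality in the opposite direction yields
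$$
\pi_e\pi_{e'}\ge S^2(1-\pi_e)(1-\pi_{e'}).
$$
Thus $S>\delta$ implies $\max\{\pi_e,\pi_{e'}\}>\delta/2$. At most $2/\delta$ edges $e$ from any vertex have $\pi_e>\delta/2$. So \eqref{count}, applied at the times $(1-1/n)\rho$, gives
$$
\dens{w_\ell\,\one\{S((1-1/n)\rho)>\delta\}}\le2\,\P(o\in X)/\delta.
$$
Let $n\to\infty$ and apply Fatou's lemma.
\end{proof}

\section{Construction of the cascade of resonances}

Put $A:=L^4$, and let $B\ge1$ be a parameter. For a number $v>0$, we say that a link is
\begin{itemize}
\item {\it $v$-charged} at time $t$ if, at that time, $|\Im F|\ge v$, $|F|\le Av$ and $\gamma\ge|F|/B$;
\item {\it $v$-critical} at time $t$ if, at that time, $|F|\ge v$, $\gamma\le Av/B$, and both endpoints are $(v/B)$-lit;
\item {\it $v$-resonant} if $|F(\rho)|\ge v$ and $\gamma(\rho)\ge v$.
\end{itemize}
A packing $w$ is {\it charged with mass $m$} if there is a deterministic $v>0$, called its {\it level}, such that $v\dens w\ge m$ and every link with $w_\ell>0$ is $v$-charged at some time in $[0,\rho]$. This time may depend on the link. {\it Critical} and {\it resonant} packings with mass $m$ are defined in the same way. Note that being resonant does not involve $B$.

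By \eqref{boole} and \eqref{count}, a resonant packing of level $v$ has density at most $CD/v$. This gives the bound that we are going to violate:
\begin{equation}\label{apriori}
\text{the mass of a resonant packing, of any length, is at most }CD.
\end{equation}
The following three propositions lead from charged packings to critical ones, from critical to resonant ones, and back. The mass increases in the second step.

\begin{proposition}\label{rise}
Let $r\le L^2$ and $m\gg B$. If there is a charged packing of length $r$ with mass $m$, then there is a critical packing of length $r$ with mass $\gtrsim m$.
\end{proposition}

\begin{proof}
Let $v$ be the level. Let $\sigma=\sigma_\ell$ be the first time when $\ell$ is $v$-charged and $|g_{xx}|,|g_{yy}|\le Dv$. By \eqref{boole} and \eqref{count}, the part of the packing with $\sigma_\ell=\infty$ has density at most $C/v$. Remove this part and apply Lemma~\ref{adapt}. We get a packing $q$ such that $q_\ell$ is $\cF_{\sigma_\ell}$-measurable and $m':=v\dens q\ge m/16$. Note that $S(\sigma)\ge D^{-2}$.

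Let $N$ be the smallest integer with $2^N>6D^2$, and put $\iota:=\eps/(ABN^2)$, where $\eps>0$ is a small absolute constant. We follow each link from its own time $\sigma$. Let $\kappa$ be the first later time when $\Im F=0$, or $\kappa:=\rho$ if there is none. For $j\ge0$, let $t_j$ be the first time $t\ge\sigma$ with $|F(t)|=2^j|F(\sigma)|$. At each time $t_j<\kappa$, we test whether
\begin{enumerate}
\item[(i)] $\gamma\ge|F|/B$;
\item[(ii)] $S\le1/2$;
\item[(iii)] $R_e,R_{e'}\le\iota|F|$;
\item[(iv)] $j=0$, or $|b(t_j)-b(t_{j-1})|\le|b(t_{j-1})|/N$.
\end{enumerate}
Let $\tau$ be the first of these times at which a test fails, or $\tau:=\kappa$ if none fails.

Whenever (ii) holds, we have $2S/3\le|bF|\le2S$. If all the tests at $t_0,\dots,t_N$ were passed, we would get
$$
1\ge|bF|(t_N)\ge(1-1/N)^N\,2^N\,|bF|(\sigma)\ge\frac{2^N}{6D^2}>1.
$$
Hence $\tau\le t_N$, and $|F|\le2^NAv$ on $[\sigma,\tau]$. Optional stopping for the bounded martingale $\Im F$ now gives
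\begin{equation}\label{mass}
m'\le\dens{q_\ell\,|\Im F(\tau)|}.
\end{equation}
We split the right side according to the reason for stopping.

{\it No test fails.} Then $\Im F(\tau)=0$ or $\tau=\rho$. The imaginary part of the resolvent is positive semidefinite, so $2|\Im F|\le\Im g_{xx}+\Im g_{yy}$. By mass transport and \eqref{leak}, this case contributes at most $D\,\E\,\Im g_{oo}(\rho)\le1$.

{\it Test (iv) fails at $t_j$.} By \eqref{ruin}, $\P(t_{j-1}<\kappa\mid\cF_\sigma)\le C2^{-j}$. Given that the tests at $t_{j-1}$ were passed, Lemma~\ref{frozen} shows that (iv) fails at $t_j$ with probability at most $CB\iota N$. Since $|F(t_j)|\le2^jAv$, the total contribution of $j=1,\dots,N$ is at most $CAB\iota N^2m'=C\eps m'$. We fix $\eps$ so that this is at most $m'/2$.

In the remaining cases, $\theta\le|F(\tau)|<2\theta$ for one of the $O(L)$ values $\theta=2^iv$ in $[v,2^NAv]$. We treat each $\theta$ separately.

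{\it Test (iii) fails.} By Lemma~\ref{maxR} and \eqref{count}, this part of $q$ has density at most $CL/(\iota\theta)$. It contributes at most $CL/\iota\lesssim B$.

{\it Test (i) holds and test (ii) fails.} Both endpoints are then $(\theta/B)$-lit. By Lemma~\ref{stay}, given $\cF_\tau$, we have $S(\rho)\gtrsim1$ with probability $\gtrsim1$. Lemma~\ref{strong} and \eqref{boole} therefore show that this part of $q$ has density $\lesssim B/\theta$. It contributes $\lesssim B$.

Since $m\gg B$, the links stopped by a failure of (i) must contribute at least $m'/4$ to \eqref{mass}. So, for some $\theta$, the part of $q$ with such a failure and with $\theta\le|F(\tau)|<2\theta$ has density $\gtrsim m/\theta$. Test (i) holds at $t_0$, where the link is charged. Thus the failure occurs at some $t_j$ with $j\ge1$, and (i) held at $t_{j-1}$. Consequently, at time $\tau$ both endpoints are $(\theta/2B)$-lit, while $\gamma<2\theta/B$. These links are $(\theta/2)$-critical at time $\tau$, which completes the proof.
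\end{proof}

\begin{proposition}\label{double}
Let $r\le L^2$ and $m\gg B\gg1$. If there is a critical packing of length $r$ with mass $m$, then there is a resonant packing of length $2r$ with mass $\gtrsim mB$.
\end{proposition}

\begin{proof}
Let $v$ be the level, and let $X$ be the set of $(v/B)$-lit vertices, so that $\P(o\in X)\le CB/v$. Apply Lemma~\ref{adapt}, and then Lemma~\ref{stay}, at the first time when each link is $v$-critical. We obtain a packing of density $\gtrsim m/v$ whose links have both endpoints in $X$ and satisfy
$$
|F(\rho)|\ge v/3,\qquad\gamma(\rho)\le\Lambda v/B,
$$
where $\Lambda$ is a fixed power of $L$. Remove the links with $S(\rho)>1$. By Lemma~\ref{strong} and $m\gg B$, the remaining packing $w$ still has density $\gtrsim m/v$.

From here on, all functions are evaluated at time $\rho$. On each link of $w$ we have $|g_{xx}g_{yy}|\ge|F|^2\ge v^2/9$, so
$$
\max\{|g_{xx}|,|g_{yy}|\}\ge u:=\frac{vB}{9\Lambda}.
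$$
As $B\gg1$, we have $u>\Lambda v/B$. Thus the minimum $\gamma$ is attained at exactly one endpoint, which we call the {\it foot} of the link. The other endpoint is its {\it head}.

Let $\omega_x$ be the total weight of the links with foot $x$. For $e$ starting at $x$, let $\omega_e\le1$ be the part of it coming from links with end $e$. If $\ell$ and $\ell'$ have the same foot $x$ and different ends at $x$, then $\ell\cup\ell'$ is a link of length $2r$ with midpoint $x$. Give it the weight
$$
w'_{\ell\cup\ell'}:=w_\ell w_{\ell'}/\omega_x.
$$
The ends of $\ell\cup\ell'$ are the ends of $\ell$ and $\ell'$ at their heads, and the new links made from a given $\ell$ have total weight at most $w_\ell$. Hence $w'$ is a packing. If $\omega_x>0$, then $x\in X$, and the new links with midpoint $x$ have total weight
$$
\frac{\omega_x^2-\sum_{e\text{ from }x}\omega_e^2}{2\omega_x}\ge\frac{\omega_x-1}2.
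$$
By mass transport, $\dens{w'}\ge\big(\dens w-\P(o\in X)\big)/2\gtrsim m/v$.

Finally, let $y,y'$ be the endpoints of a new link with midpoint $x$. They are heads, so $|g_{yy}|,|g_{y'y'}|\ge u$. By \eqref{prod},
$$
|g_{yy'}|=\frac{|g_{yx}|\,|g_{xy'}|}{|g_{xx}|}\ge\frac{(v/3)^2}{\Lambda v/B}=u.
$$
So $w'$ is resonant at level $u$, with mass $u\dens{w'}\gtrsim mB$.
\end{proof}

\begin{proposition}\label{recharge}
Let $2\le r\le L^2$ and $m\gg B$. If there is a resonant packing of length $r$ with mass $m$, then there is a charged or a critical packing of length $r$ with mass $\gtrsim m$.
\end{proposition}

\begin{proof}
Let $w$ be the packing and $u$ its level, and put $v:=u/A$. Since $\dens w\le k/2$, we have $v\ge2m/(Ak)\ge1/k$. By \eqref{far}, every link of length $r$ has $|F(0)|<v$.

For any link, let $\tau$ be the first time when both its endpoints are $(v/B)$-lit. Call the link {\it exceptional} if $\tau\le\rho$, $|F(\tau)|<v$, and afterwards $|F|$ reaches $Av$ while $|\Im F|$ stays below $v$. This requires a planar Brownian motion to travel a distance $(A-1)v$ inside a strip of width $2v$, so it has probability at most $Ce^{-cA}$ given $\cF_\tau$. There are at most $D^r\le e^{L^3}$ links with endpoint $o$. Using \eqref{boole}, the set of all exceptional links has density at most
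$$
e^{L^3}\cdot\frac{CB}v\cdot e^{-cL^4}\le\frac Bv.
$$

Now consider a $u$-resonant link that is not exceptional. It has $\tau\le\rho$. If $|F(\tau)|\ge v$, then $\tau>0$, so one endpoint $x$ has $|g_{xx}(\tau)|=v/B$, and the link is $v$-critical at time $\tau$. Otherwise, since $|F(\rho)|\ge Av$, there is a time after $\tau$ at which $|\Im F|=v$ and $|F|\le Av$. At that time the link is $v$-charged if $\gamma\ge|F|/B$, and $v$-critical if not.

Restricting $w$ to one of the two types, we get a packing of level $v$ with mass at least $(m/A-B)/2\gtrsim m$.
\end{proof}

\section{Delocalization on trees and on graphs of large girth}

\begin{proof}[Proof of Theorem~\ref{main}]
The initial edges, each with weight $1$, form a packing of length $1$ and density at least $ck/L$. By \eqref{init}, their values $\Im F(0)$ lie in $O(L)$ dyadic intervals $[v,2v)$ with $v\ge c\min\{1/\lambda,1/\sqrt k\}$. Again by \eqref{init}, the edges belonging to the interval $[v,2v)$ are $v$-charged at time $0$, for every $B\ge1$. Choosing the interval of largest density, we get a charged packing with mass
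$$
m_0\gtrsim\min\{k/\lambda,\sqrt k\}\gtrsim L^{C_0/2}.
$$

Define $m_{j+1}:=m_j^{\sqrt2}$. Suppose that $2^j\le L^2$ and that we have a packing of length $2^j$ with mass $m_j$, which is the above charged packing if $j=0$, and is resonant if $j\ge1$. Take $B:=\sqrt{m_j}$. If $C_0$ is large enough, then $m_j\gg B\gg1$, even after the losses in the three propositions. Apply Proposition~\ref{recharge} if $j\ge1$, then Proposition~\ref{rise} if the packing at hand is charged, and finally Proposition~\ref{double}. The result is a resonant packing of length $2^{j+1}$ with mass
$$
L^{-C}m_j^{3/2}\ge m_{j+1}.
$$
The inequality holds for large $C_0$, since $m_j\ge m_0$ and $C$ depends on neither $j$ nor $C_0$.

By induction, we reach the first $j$ with $2^j>L^2$. There we have a resonant packing with mass
$$
m_j=m_0^{2^{j/2}}\ge m_0^L\ge D^2,
$$
which contradicts \eqref{apriori}. Hence \eqref{contra} is false.
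\end{proof}

\begin{proof}[Proof of Corollary~\ref{finite}]
Let $E_i$ be the eigenvalue of $\psi_i$, let $o_n$ be a uniform vertex of $\Gamma_n$, and put
$$
\nu_n:=\sum_i|\psi_i(o_n)|^2\,\one\{|\psi_i(o_n)|>\eps\}\,\delta_{E_i}.
$$
The average in the statement equals $1-\E\,\nu_n(\R)$. The measure $\nu_n$ is dominated by $\mu_{o_n}$, and it is supported on at most $\eps^{-2}$ points of $[-D-\lambda,D+\lambda]$.

Take a subsequence that realizes the lower limit, and along which the rooted marked graphs and the measures $\nu_n$ converge jointly in law. The limit consists of a unimodular tree $(T,o;V)$ satisfying \eqref{hyp} and a measure $\nu$ supported on at most $\eps^{-2}$ points. The moments of the spectral measure at the root are continuous in the local topology, so $\nu\le\mu_o$. As $\nu$ is atomic, $\nu(\R)\le1-\mu_o^\ac(\R)$. Taking expectations and applying Theorem~\ref{main} gives the claim.
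\end{proof}

\begin{thebibliography}{99}

\bibitem{AM}
M. Aizenman and S. Molchanov.
Localization at large disorder and at extreme energies: an elementary derivation.
{\it Comm. Math. Phys.} {\bf 157} (1993), 245--278.

\bibitem{ASW}
M. Aizenman, R. Sims and S. Warzel.
Stability of the absolutely continuous spectrum of random Schr\"odinger operators on tree graphs.
{\it Probab. Theory Related Fields} {\bf 136} (2006), 363--394.

\bibitem{AW}
M. Aizenman and S. Warzel.
Resonant delocalization for random Schr\"odinger operators on tree graphs.
{\it J. Eur. Math. Soc.} {\bf 15} (2013), 1167--1222.

\bibitem{AWbook}
M. Aizenman and S. Warzel.
{\it Random Operators: Disorder Effects on Quantum Spectra and Dynamics.}
Grad. Stud. Math. 168, Amer. Math. Soc., 2015.

\bibitem{AL}
D. Aldous and R. Lyons.
Processes on unimodular random networks.
{\it Electron. J. Probab.} {\bf 12} (2007), 1454--1508.

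\bibitem{AB}
A. Arras and C. Bordenave.
Existence of absolutely continuous spectrum for Galton--Watson random trees.
{\it Comm. Math. Phys.} {\bf 403} (2023), 495--527.

\bibitem{Bapst}
V. Bapst.
The large connectivity limit of the Anderson model on tree graphs.
{\it J. Math. Phys.} {\bf 55} (2014), 092101.

\bibitem{BO}
S. Becker and I. Oltman.
Quantum percolation conjecture on regular trees.
{\tt arXiv:2609.38017}

\bibitem{Bperc}
C. Bordenave.
On quantum percolation in finite regular graphs.
{\it Ann. Henri Poincar\'e} {\bf 16} (2015), 2465--2497.

\bibitem{Btour}
C. Bordenave.
Sparse graphs and their Benjamini--Schramm limits: a spectral tour.
{\tt arXiv:2510.10299}

\bibitem{BSV}
C. Bordenave, A. Sen and B. Vir\'ag.
Mean quantum percolation.
{\it J. Eur. Math. Soc.} {\bf 19} (2017), 3679--3707.

\bibitem{BCS}
E. Bordiga, G. Cipolloni and M. Salvi.
Sharp threshold for the emergence of absolutely continuous spectrum in Galton--Watson trees.
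{\tt arXiv:2612.26946}

\bibitem{Davis}
B. Davis.
Brownian motion and analytic functions.
{\it Ann. Probab.} {\bf 7} (1979), 913--932.

\bibitem{Durrett}
R. Durrett.
{\it Brownian Motion and Martingales in Analysis.}
Wadsworth, 1984.

\bibitem{FHS}
R. Froese, D. Hasler and W. Spitzer.
Absolutely continuous spectrum for the Anderson model on a tree: a geometric proof of Klein's theorem.
{\it Comm. Math. Phys.} {\bf 269} (2007), 239--257.

\bibitem{FHScor}
R. Froese, D. Hasler and W. Spitzer.
Absolutely continuous spectrum for a random potential on a tree with strong transverse correlations and large weighted loops.
{\it Rev. Math. Phys.} {\bf 21} (2009), 709--733.

\bibitem{Keller}
M. Keller.
Absolutely continuous spectrum for multi-type Galton Watson trees.
{\it Ann. Henri Poincar\'e} {\bf 13} (2012), 1745--1766.

\bibitem{Klein}
A. Klein.
Extended states in the Anderson model on the Bethe lattice.
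{\it Adv. Math.} {\bf 133} (1998), 163--184.

\bibitem{Salez}
J. Salez.
Spectral atoms of unimodular random trees.
{\it J. Eur. Math. Soc.} {\bf 22} (2020), 345--363.

\end{thebibliography}
\end{document}
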